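\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\PRF}{\mathrm{PRF}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\tg}{\mathrm{tag}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\F}{\mathbb{F}}

\title{Separating Samplable and Distribution-Free PAC Learning\\ under Standard Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A PAC learner must succeed under every input distribution. A samplable PAC learner must succeed only under distributions generated by small circuits. For families of polynomial-size circuits, these two models were known to differ only relative to oracles, or under a conjecture on explicit evasive sets that Blanc, Koch, Lange, Strassle, and Tan (2026) introduced for this purpose.

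We separate the models under two standard assumptions: one-way functions exist, and $\mathsf{E}$ requires nondeterministic circuits of exponential size. We construct a family of polynomial-size circuits that one deterministic algorithm learns to error $\varepsilon$ in time $\poly(n,s,1/\varepsilon)$ under every distribution generated by a circuit of size $s$, even if this circuit depends on the target. Under arbitrary distributions, no polynomial-size circuit predicts the family with non-negligible advantage. The proof takes the forgery argument behind the hardness of mistake-bounded language generation and applies it to the distribution instead of the learner.
\end{abstract}

\newpage

\section{Introduction}

In Valiant's PAC model~\cite{valiant}, the learner has to run in polynomial time, while the distribution of examples is arbitrary. Producing even one example may take exponential time. Blum, Furst, Kearns, and Lipton~\cite{bfkl} considered a more balanced variant, now called \emph{samplable PAC learning}, in which the examples are generated by a small circuit. The circuit is unknown to the learner and is otherwise unrestricted. If data always come from efficient processes, this variant loses nothing of practical interest. But does it gain anything? That is, is there a family of efficiently computable functions that can be learned in polynomial time under samplable distributions, and not under all distributions?

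If $\mathsf{P}=\mathsf{NP}$, all such families are learnable in both models, so a positive answer needs an assumption. The first evidence came from specially built oracles, in the works of Xiao~\cite{xiao} and of Hirahara and Nanashima~\cite{hn}. Recently, Blanc, Koch, Lange, Strassle, and Tan~\cite{blanc} took up the question directly. They separated the models unconditionally for a family of functions of exponential circuit complexity. For polynomial-size circuits, they obtained a separation from one-way functions together with a new conjecture, the existence of \emph{explicit evasive sets}. Such a set has superpolynomial size and is recognized by a polynomial-size circuit, yet a sampler of size $s$ can do little more than memorize its elements: all but $\varepsilon$ of the mass it puts on the set lies on $\poly(s,1/\varepsilon)$ points. They proved that the conjecture holds relative to a random oracle. As far as we know, neither the conjecture nor the separation has been derived from standard assumptions.

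\medskip

In this paper, we obtain the separation from standard assumptions. Our starting point is a lower bound of Jimenez, Kozachinskiy, and Opazo~\cite{jko} for the polynomial-time version of mistake-bounded language generation~\cite{kpr}. They consider a language of signed messages. Whoever outputs a fresh word of this language has forged a signature, so an efficient generator can only repeat the words it was shown. They then split the verification of a signature into clauses, which carries the hardness over to local constraints. Signatures have been placed inside examples in other hardness results too, for membership queries~\cite{ak}, for private synthetic data (together with PCPs)~\cite{uv}, and for learning to sample~\cite{dds,rv,klz}.

In all these works, the party that cannot produce fresh words is the algorithm. We want it to be the distribution. A distribution that cannot produce many different positive examples is easy to learn from, since it is enough to memorize them. The obstacle is that a sampler is a non-uniform circuit that may depend on the target, so it may contain every signing key. An evasive set is, in effect, a signature scheme for which no short signing key exists, and the usual cryptographic assumptions do not seem to provide one. We show that local checks give a weaker object that is sufficient. A sampler can forge as many words as it likes, but its forgeries contradict each other, and we arrange for any contradiction to reveal the part of the target that the learner cannot memorize.

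\section{Our Results}

\subsection{The Separation}

We use two assumptions, stated formally in Section~\ref{sec_model}. The first is the existence of one-way functions, which is also used in~\cite{blanc}. The second is that $\mathsf{E}=\mathsf{DTIME}(2^{O(n)})$ is hard for nondeterministic circuits of exponential size. This is the usual assumption under which $\mathsf{AM}=\mathsf{NP}$~\cite{mv}. Assumptions of this kind have been applied to samplers since the work of Trevisan and Vadhan on extractors~\cite{tv}.

\begin{theorem}
\label{thm_main}
Assume that one-way functions exist and that $\mathsf{E}$ is hard for exponential-size nondeterministic circuits. Then there is a family of functions with polynomial-size circuits that is polynomial-time learnable under samplable distributions, but is not polynomial-time PAC learnable.
\end{theorem}

Both halves hold in a strong form. The learner is deterministic, uses only the positive examples, never accepts a negative example, and need not be told the size of the sampler. The lower bound applies to non-uniform learners with arbitrary hypotheses, and it excludes even weak learning. We bypass the conjecture of~\cite{blanc} and do not prove it.

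\subsection{A Generation Lower Bound for Samplers}

Fix an exponential-size probabilistically checkable proof (PCP) for the values of a hard function. We ``sign'' a message by attaching a few local views of this proof, at places determined by the message. A small circuit can check that each view is accepting, although it cannot tell whether the view comes from the genuine proof. We do this at many scales at once, which we call \emph{levels}.

Our main technical statement is a dichotomy (Lemma~\ref{lem_dichotomy}). A sampler of size $s$ that outputs accepted words either concentrates on polynomially many messages, or has a noticeable chance of contradicting itself, in two independent runs, about a bit of a polynomial-size level. Otherwise its views would fit together into a proof, and the sampler would yield a small nondeterministic circuit for the hard function.

To profit from a contradiction, we require each bit of a view to carry a secret tag, as in Lamport's one-time signatures~\cite{lamport}. The tags of the two possible values of a bit XOR to the key of the next level. Punishing a double signature by exposing a secret is an idea of Chaum, Fiat, and Naor~\cite{cfn}. Keys that unlock only later keys appear in Blum's separation of PAC and online learning~\cite{blum}. An unbounded distribution can follow the genuine proof, in which case no key is ever exposed.

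\subsection{Further Observations}

With subexponentially secure one-way functions, the gap between the models becomes polynomial time versus $2^{n^{\Omega(1)}}$ time. We also show that any separation yields efficiently verifiable strings of high circuit complexity, which explains why a circuit lower bound appears among our assumptions.

\section{Samplable PAC Learning}
\label{sec_model}

Circuits have gates of fan-in at most 2, and the size of a circuit counts its inputs, gates, and outputs. A distribution on $\{0,1\}^n$ has \emph{size $s$} if it is the output distribution of a circuit of size at most $s$ on a uniform input.

A \emph{learner} is a polynomial-time algorithm, possibly randomized. It gets $1^n$, an accuracy parameter $\varepsilon$, and $N$ pairs $(x,\varphi(x))$ with independent $x\sim D$, and it outputs a circuit $\psi$. Its \emph{expected error} is the probability that $\psi(x)\neq\varphi(x)$, over the sample, the coins of the learner, and a fresh $x\sim D$.

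\begin{definition}
Let $\mathcal{C}=\{\mathcal{C}_n\}_{n=1}^\infty$, where $\mathcal{C}_n$ is a family of Boolean functions on $\{0,1\}^n$.

We call $\mathcal{C}$ \textbf{polynomial-time PAC learnable} if there are a learner and a polynomial $p$ such that, for all $n,\varepsilon$, all $\varphi\in\mathcal{C}_n$, and all $D$, the expected error with $N=p(n,1/\varepsilon)$ examples is at most $\varepsilon$.

We call $\mathcal{C}$ \textbf{polynomial-time learnable under samplable distributions} if the same holds for all $s$ and all $D$ of size $s$, where now $N=p(n,s,1/\varepsilon)$ and the learner is also given $s$.
\end{definition}

The circuit for $D$ may depend on $\varphi$. By Markov's inequality, expected error $\varepsilon\delta$ gives error at most $\varepsilon$ with probability $1-\delta$, so this definition agrees with the one that has a confidence parameter.

\begin{assumption}
\label{as_owf}
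There is a one-way function secure against polynomial-size circuits.
\end{assumption}

By~\cite{hill,ggm}, this gives a pseudorandom function. That is a polynomial-time computable family $\PRF_k\colon\{0,1\}^\lambda\to\{0,1\}^\lambda$, $k\in\{0,1\}^\lambda$, such that oracle circuits of size $\poly(\lambda)$ have negligible advantage in distinguishing $\PRF_k$, for a uniform $k$, from a uniformly random function.

\begin{assumption}
\label{as_hard}
There are a Boolean function $g\in\mathsf{E}$ and a constant $\beta>0$ such that, for all sufficiently large $m$, no nondeterministic circuit of size at most $2^{\beta m}$ computes $g$ on $\{0,1\}^m$.
\end{assumption}

Here a nondeterministic circuit computes $g$ if it has an accepting guess exactly on the inputs $x$ with $g(x)=1$. We also need two unconditional results.

\begin{theorem}[\cite{bghsv}, see also \cite{bv}]
\label{thm_pcp}
Every language $Q\in\mathsf{NTIME}(2^{O(n)})$ has a verifier that, on an input of length $n$, uses $O(n)$ random bits, runs in time $\poly(n)$, and makes non-adaptive queries to a proof of length $2^{O(n)}$. If the input is in $Q$, some proof is accepted with probability 1. Otherwise, every proof is accepted with probability at most $1/2$.
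\end{theorem}

\begin{theorem}[\cite{guv}]
\label{thm_ext}
For all positive integers $\lambda,\kappa$ with $2\kappa\le\lambda$, there is a function $\Ext\colon\{0,1\}^\lambda\times\{0,1\}^d\to\{0,1\}^\kappa$ with $d=O(\log\lambda)$, computable in time $\poly(\lambda)$, with the following property. If $J\subseteq\{0,1\}^\lambda$ has at least $2^{2\kappa}$ elements, then $\Ext(j,e)$, for uniform $j\in J$ and $e\in\{0,1\}^d$, is within statistical distance $1/32$ of uniform.
\end{theorem}

In particular, the image of $J\times\{0,1\}^d$ contains at least a $31/32$ fraction of $\{0,1\}^\kappa$. This is the only property of $\Ext$ that we use.

\section{Local Checks with No Small Consistent Generator}
\label{sec_checks}

A \emph{system of checks} consists of a set of \emph{cells}, each of which can hold a bit, and a set of \emph{checks}. A check $r$ reads a set of cells and accepts some of the assignments to this set. A \emph{view} is a pair $(r,a)$, where $a$ is an assignment accepted by $r$. Two views \emph{conflict} if they give different bits to a common cell.

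\begin{lemma}
\label{lem_checks}
Under Assumption~\ref{as_hard}, there are integers $c\ge1$, $m_0\ge3$ and a constant $\gamma>0$ such that, for every $m\ge m_0$, there is a system of checks with the following properties. Its cells and its checks are both indexed by $\{0,1\}^{cm}$, and:
\begin{itemize}
\item[a)] given $m$ and a check $r$, one can list the cells read by $r$, and decide whether $r$ accepts a given assignment, in time $\poly(m)$;
\item[b)] some assignment $\Pi_m$ to all the cells is accepted by every check;
\item[c)] let $G$ be a circuit of size at most $2^{\gamma m}$ whose output is always a view or the symbol $\bot$. If at least a $31/32$ fraction of the checks occur in outputs of $G$, then two outputs of $G$ conflict.
\end{itemize}
\end{lemma}

\begin{proof}
We start with the low-degree extension of $g$, as in~\cite{bfnw}. Set $\ell=\lceil\log_2m\rceil$, $h=2^\ell\ge4$, and $t=\lceil m/\ell\rceil$. Let $\F$ be the field with $h^3$ elements, and fix $H\subseteq\F$ of size $h$. Cutting a string into blocks of $\ell$ bits gives an injection $x\mapsto\bar x$ from $\{0,1\}^m$ to $H^t$. Let $P_m\colon\F^t\to\F$ be the polynomial of degree less than $h$ in each variable that equals $g(x)$ at each $\bar x$ and vanishes on the rest of $H^t$. Since $t\le m\le h$, its total degree is less than $h^2$.

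A point of $\F^t$ takes $3\ell t=O(m)$ bits, and $P_m$ can be evaluated in time $2^{O(m)}$ by interpolation. Hence the language
\[Q=\{(1^m,y,v)\mid y\in\F^t,\ v\in\F,\ P_m(y)=v\}\]
is in $\mathsf{E}$. Let $V$ be its verifier from Theorem~\ref{thm_pcp}.

For each $y\in\F^t$, the system has $3\ell$ \emph{value cells}, which together hold an element of $\F$. For each pair $(y,v)$, it has a block of cells that holds a proof for the input $(1^m,y,v)$. For a large enough constant $c$, all these cells can be indexed by $cm$-bit strings, and the remaining indices are never read. A check is a pair $(y,w)$ with $w\in\{0,1\}^{cm-3\ell t}$. We take $c$ so large that $w$ can serve as the random string of $V$, which ignores the surplus bits.

The check $(y,w)$ reads the value cells of $y$. For every $v\in\F$, it also reads the cells of block $(y,v)$ that $V$ queries on input $(1^m,y,v)$ with random string $w$. It accepts if $V$ accepts for the particular $v$ written in the value cells. As $|\F|=\poly(m)$, we get a). For b), write $P_m(y)$ in the value cells of $y$, a correct proof in block $(y,P_m(y))$, and zeros elsewhere.

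\medskip

To prove c), set $\gamma=\beta/2$ and suppose that no two outputs of $G$ conflict. We will compute $g$ by a small nondeterministic circuit. All the views output by $G$ agree with a single assignment $\Pi'$ to all the cells, and $\Pi'$ is accepted by every check that occurs in an output.

Call $y$ \emph{good} if more than half of the checks $(y,w)$ occur in outputs of $G$. At most a $1/16$ fraction of the points are not good. If $y$ is good and $\Pi'$ has $v$ in the value cells of $y$, then $V$ accepts the contents of block $(y,v)$ with probability greater than $1/2$. Therefore $v=P_m(y)$.

A \emph{certificate} for $(y,v)$ is an input on which $G$ outputs a view of some check $(y,w)$ with $v$ in the value cells. By the previous paragraph,
\begin{equation}
\label{eq_cert}
\text{if $y$ is good, then $(y,v)$ has a certificate if and only if $v=P_m(y)$.}
\end{equation}

We decode along lines, demanding certificates for most points of a line, in the spirit of~\cite{ff}. Fix $x\in\{0,1\}^m$. Call a direction $z\in\F^t$ \emph{good for $x$} if the point $\bar x+\tau z$ is good for at least $3/4$ of the non-zero $\tau\in\F$. For a uniform $z$, each of these points is uniform. By Markov's inequality, $z$ is good for $x$ with probability at least $3/4$.

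Consider the following nondeterministic test for $(x,z)$. Guess a univariate polynomial $q$ of degree less than $h^2$ with $q(0)=1$. Then guess and verify certificates for $(\bar x+\tau z,q(\tau))$ for at least $3/4$ of the non-zero $\tau$. We claim that if $z$ is good for $x$, then the test can be passed exactly when $g(x)=1$. If $g(x)=1$, take $q(\tau)=P_m(\bar x+\tau z)$ and apply \eqref{eq_cert}. Conversely, suppose that the test is passed. At least $(h^3-1)/2\ge h^2$ values of $\tau$ both give a good point and come with a certificate. By \eqref{eq_cert}, we have $q(\tau)=P_m(\bar x+\tau z)$ for all these values. The two polynomials in $\tau$ are thus equal, and $g(x)=q(0)=1$.

Choose $8m$ independent uniform directions. For a fixed $x$, Hoeffding's inequality bounds the probability that at most half of them are good for $x$ by $e^{-m}<2^{-m}$. So we can fix $8m$ directions such that, for every $x$, more than half are good for $x$. Our circuit accepts $x$ if it passes the test for more than half of these directions. It computes $g$ on $\{0,1\}^m$ and has size $\poly(m)\cdot2^{\gamma m}$. This contradicts Assumption~\ref{as_hard} once $m_0$ is large enough.
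\end{proof}

\section{A Dichotomy for Samplers}
\label{sec_dichotomy}

From now on, $c,m_0,\gamma$ are as in Lemma~\ref{lem_checks}. Let $\lambda\ge2cm_0$ and $M=\lfloor\lambda/(2c)\rfloor$. The integers $m_0,\ldots,M$ are called \emph{levels}. At level $m$ we use the $m$-th system of checks, and different levels have disjoint sets of cells. Let $\Pi$ be the union of the assignments $\Pi_m$, and let $\Ext_m$ be the function from Theorem~\ref{thm_ext} for $\kappa=cm$.

A \emph{message} is a string $j\in\{0,1\}^\lambda$. The \emph{checks of $j$} at level $m$ are the checks $\Ext_m(j,e)$, for all seeds $e$. Let $S(j)$ be the set of cells, over all levels, that are read by the checks of $j$. It can be listed in time $\poly(\lambda)$.

A \emph{word} is a pair $(j,a)$ with $a\colon S(j)\to\{0,1\}$. It is \emph{valid} if all the checks of $j$ accept $a$, which can be decided in time $\poly(\lambda)$. For every $j$, the word $(j,\Pi|_{S(j)})$ is valid. Two words \emph{conflict at level $m$} if they give different bits to a common cell of this level. Finally, set
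\[K_m=2^{(4c+4)m+2}.\]

\begin{lemma}
\label{lem_dichotomy}
There is a constant $c_1$ such that the following holds. Let $W$ be a circuit of size at most $s$ whose output is always a valid word or $\bot$, and let $m$ be a level with $2^{\gamma m}\ge s\lambda^{c_1}$. Then, for $W$ run on uniform inputs, at least one of two statements is true:
\begin{itemize}
\item[a)] with probability at least $1/K_m$, two independent runs output words that conflict at level $m$;
\item[b)] there is a set $J$ of at most $K_m$ messages such that $W$ outputs a word with a message outside $J$ with probability at most $2^{-m}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that both statements are false. Write $T=2^{(2c+2)m}$, so that $K_m=4T^2$. Call a message \emph{light} if it appears in the output of $W$ with probability less than $1/K_m$. At most $K_m$ messages are not light. As b) is false, the probability $\mu$ of getting a light message exceeds $2^{-m}$.

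Lemma~\ref{lem_checks} is about circuits with no conflicts at all, whereas $W$ may have rare ones. We remove them by restricting $W$ to $T$ pairwise independent inputs. Namely, take a uniformly random matrix $A$ and vector $v$ over $\F_2$ of suitable dimensions, and run $W$ on $Ai+v$ for all $i\in\{0,1\}^{(2c+2)m}$. For $i\ne i'$, the two inputs are uniform and independent. There are fewer than $T^2/2$ pairs of runs, which gives the following bounds.
\begin{itemize}
\item Since a) is false, the probability that some pair conflicts at level $m$ is at most $T^2/(2K_m)=1/8$.
\item A given pair has the same light message with probability at most $1/K_m$. So the probability that some pair does is at most $1/8$.
\item The number of runs with a light message has mean $\mu T>2^{(2c+1)m}\ge8$ and variance at most $\mu T$. By Chebyshev's inequality, it is below $\mu T/2$ with probability at most $4/(\mu T)\le1/2$.
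\end{itemize}
Hence we can fix $A$ and $v$ so that the $T$ runs have no conflict at level $m$ and contain at least $\mu T/2\ge2^{2cm}$ distinct messages.

Define a circuit $G$ with input $(i,e)$ as follows. It computes $W(Ai+v)$ and outputs $\bot$ if the result is $\bot$. If the result is a word $(j,a)$, it outputs the check $r=\Ext_m(j,e)$ and the restriction of $a$ to the cells read by $r$. This is a view, because the word is valid. Outputs with the same $i$ do not conflict, as they are restrictions of the same $a$. Outputs with different $i$ do not conflict by the choice of $A$ and $v$. By Theorem~\ref{thm_ext}, at least a $31/32$ fraction of the checks of level $m$ occur in outputs of $G$. The size of $G$ is $O(sm)+\poly(\lambda)$, which is at most $s\lambda^{c_1}\le2^{\gamma m}$ for a suitable constant $c_1$. This contradicts Lemma~\ref{lem_checks}c).
\end{proof}

\section{An Upper Bound for Samplable Distributions}
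\label{sec_upper}

We now define the family. Each of its functions is specified by a key $k\in\{0,1\}^\lambda$, from which we derive a chain of keys:
\[k_{m_0}=k,\qquad k_{m+1}=\PRF_{k_m}(1^\lambda)\quad\text{for } m=m_0,\ldots,M.\]
For a cell $u$ of level $m$, let $\widehat u$ be its $cm$-bit index padded with zeros to length $\lambda$. Since $cm<\lambda$, we have $\widehat u\ne1^\lambda$. The cell has two \emph{tags}, one for each bit it can hold:
\[\tg_k(u,0)=\PRF_{k_m}(\widehat u),\qquad \tg_k(u,1)=\PRF_{k_m}(\widehat u)\oplus k_{m+1}.\]
For a message $j$, let $\lab_k(j)$ be the first bit of $\PRF_{k_{M+1}}(j)$.

An \emph{example} is a triple $x=(j,a,\sigma)$, where $(j,a)$ is a word and $\sigma\colon S(j)\to\{0,1\}^\lambda$. Its \emph{pieces} are the triples $(u,a(u),\sigma(u))$ for $u\in S(j)$. The level of a piece is the level of its cell. A piece is \emph{correct} if $\sigma(u)=\tg_k(u,a(u))$. Define
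\[\varphi_k(j,a,\sigma)=1\iff (j,a)\text{ is valid, all the pieces are correct, and }\lab_k(j)=1.\]

We encode an example by writing $j$, followed by $a(u)$ and $\sigma(u)$ for all $u\in S(j)$ in a fixed order. This takes at most $\lambda^{c_2}$ bits for a constant $c_2$. For input length $n$, we set $\lambda=\lfloor n^{1/c_2}\rfloor$ and read every $n$-bit string as an example, ignoring the surplus bits. Note that $|S(j)|\le n$. Let
\[\mathcal{C}_n=\{\varphi_k\mid k\in\{0,1\}^\lambda\}.\]
For the finitely many $n$ with $\lambda<2cm_0$, let $\mathcal{C}_n$ contain only the zero function. The value $\varphi_k(x)$ is computable from $k$ and $x$ in polynomial time, so the family has polynomial-size circuits.

\begin{theorem}
\label{thm_upper}
The family $\mathcal{C}$ is polynomial-time learnable under samplable distributions.
\end{theorem}

\begin{proof}
The learner discards the negative examples. We say that a message or a piece is \emph{seen} if it occurs in a positive example of the sample. There are two possibilities.

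If no two positive examples conflict, the hypothesis accepts $(j,a,\sigma)$ when $(j,a)$ is valid and both $j$ and all the pieces are seen.

Otherwise, let $m^*$ be the lowest level at which two positive examples conflict. The learner holds both tags of some cell of this level, and their XOR is $k_{m^*+1}$. From this key it computes all the later keys. The hypothesis accepts $(j,a,\sigma)$ when $(j,a)$ is valid, all the pieces of level at most $m^*$ are seen, all the pieces of higher levels are correct, and $\lab_k(j)=1$. The last two conditions can be tested with the recovered keys.

The learner runs in time $\poly(n,N)$. Every seen piece is correct, and every seen message $j$ has $\lab_k(j)=1$. Therefore, in both cases, the hypothesis has three properties:
\begin{itemize}
\item[(i)] it rejects every negative example;
\item[(ii)] it accepts every positive example whose message and pieces are all seen;
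\item[(iii)] if two positive examples of the sample conflict at level $m$, then it accepts every positive example whose pieces of level at most $m$ are all seen.
\end{itemize}

We will use a simple bound on unseen items. Fix a list of $L$ items, each a message or a piece. If a draw from $D$ is positive and contains a given item with probability $\rho$, then a fresh draw is positive and contains it while it is unseen with probability $\rho(1-\rho)^N\le1/N$. Hence
\begin{equation}
\label{eq_unseen}
\Pr[\text{a fresh example is positive and contains an unseen item of the list}]\le L/N.
\end{equation}

Now fix $k$, a distribution $D$ of size $s$, and $\varepsilon>0$. Let $W$ be the circuit that runs the sampler for $D$, obtains $(j,a,\sigma)$, and outputs $(j,a)$ if this example is positive and $\bot$ otherwise. It outputs only valid words or $\bot$, and its size $s'$ is at most $s+\poly(n)$. Let $m\ge m_0$ be the least integer such that
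\[2^{\gamma m}\ge s'\lambda^{c_1}\qquad\text{and}\qquad 2^m\ge2/\varepsilon.\]
Then $K=K_m$ is bounded by a fixed polynomial in $n$, $s$, and $1/\varepsilon$. If $m\le M$, one of the statements of Lemma~\ref{lem_dichotomy} holds for $W$. If $m>M$, then $2^\lambda<2^{2cm}\le K$, so statement b) holds with $J$ equal to the set of all messages.

Suppose that $m\le M$ and a) holds. Split the sample into $\lfloor N/2\rfloor$ disjoint pairs. For $N\ge2$, the probability that no pair consists of two positive examples conflicting at level $m$ is at most $(1-1/K)^{\lfloor N/2\rfloor}\le3K/N$. The number of correct pieces of level at most $m$ is at most $2\sum_{m'\le m}2^{cm'}\le4\cdot2^{cm}\le K$. By (i), (iii), and \eqref{eq_unseen}, the expected error is at most $4K/N$.

Suppose that b) holds. The positive examples with a message outside $J$ have probability at most $2^{-m}\le\varepsilon/2$. The other positive examples contain, altogether, at most $K$ messages and at most $2nK$ pieces, because each message has at most $n$ cells and each cell has two correct pieces. By (i), (ii), and \eqref{eq_unseen}, the expected error is at most $\varepsilon/2+3nK/N$.

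In both cases, any $N\ge8nK/\varepsilon$ gives expected error at most $\varepsilon$.
\end{proof}

\section{A Lower Bound for Arbitrary Distributions}
\label{sec_lower}

Let $D_k$ be the following distribution. Choose a uniform message $j$, take $a=\Pi|_{S(j)}$, and attach the correct tags. The resulting word is always valid, so the label of the example is $\lab_k(j)$.

\begin{theorem}
\label{thm_lower}
Let $\mathcal{A}$ be a circuit of size $Z$ that gets $N$ examples from $D_k$, labeled by $\varphi_k$, and one more unlabeled example from $D_k$. Suppose that, for a uniform $k$, it outputs the label of the last example with probability at least $1/2+\eta$. Then there is an oracle circuit of size $Z\cdot\poly(n)$ that distinguishes $\PRF$ from a random function with advantage at least $(\eta-Z2^{-\lambda})/\lambda$.
\end{theorem}

\begin{proof}
Let $j_1,\ldots,j_N$ be the messages of the labeled examples, and let $j_0$ be the message of the last one. They are independent of $k$, and $j_0$ coincides with one of the others with probability at most $N2^{-\lambda}\le Z2^{-\lambda}$. So we can fix the messages in such a way that $j_0\notin\{j_1,\ldots,j_N\}$ and $\mathcal{A}$ succeeds with probability at least $1/2+\eta-Z2^{-\lambda}$ over $k$. This also fixes the words $(j_i,\Pi|_{S(j_i)})$. They take at most $(N+1)n$ bits, and we hardwire them into the distinguisher, which therefore never has to compute $\Pi$.

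For $m=m_0,\ldots,M+1$, define an experiment $E_m$ with these words. Each cell of a level below $m$ gets an independent uniform tag, which is used in all the examples that contain this cell. The key $k_m$ is uniform and independent of these tags. The later keys, the tags of levels $m$ and higher, and the labels are derived from $k_m$ as in Section~\ref{sec_upper}. In a last experiment $E_{M+2}$, all the cells get independent uniform tags and all the messages get independent uniform labels.

The experiment $E_{m_0}$ is the real one. In $E_{M+2}$, the label of $j_0$ is independent of the input of $\mathcal{A}$, so $\mathcal{A}$ succeeds with probability $1/2$. There are at most $\lambda$ steps between them. Hence, for some $m\le M+1$, the success probabilities in $E_m$ and $E_{m+1}$ differ by at least $(\eta-Z2^{-\lambda})/\lambda$.

In $E_m$, the key $k_m$ is used only through calls to $\PRF_{k_m}$. Given an oracle $O$, the distinguisher runs $E_m$ with $O$ in place of $\PRF_{k_m}$ and reports whether $\mathcal{A}$ succeeded. If $O=\PRF_{k_m}$ for a uniform $k_m$, this is $E_m$. We claim that if $O$ is a random function, this is $E_{m+1}$. For $m=M+1$, the claim is immediate. For $m\le M$, the key $k_{m+1}=O(1^\lambda)$ is uniform. All the words agree with $\Pi$, so only one tag of a cell $u$ of level $m$ is ever used. That tag is $O(\widehat u)$ if $\Pi(u)=0$, and $O(\widehat u)\oplus k_{m+1}$ if $\Pi(u)=1$. The points $\widehat u$ are distinct and differ from $1^\lambda$. These tags are therefore uniform, independent of each other, and independent of $k_{m+1}$, as required.

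The distinguisher has size $Z\cdot\poly(n)$, and its random choices can be fixed by averaging.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Theorem~\ref{thm_upper}, it remains to show that $\mathcal{C}$ is not polynomial-time PAC learnable. Suppose that it is. Run the learner with $\varepsilon=1/4$ and evaluate its hypothesis on the last example. After fixing the coins of the learner, we get polynomial-size circuits $\mathcal{A}$ as in Theorem~\ref{thm_lower} with $\eta=1/4$. Since $n=\poly(\lambda)$, this contradicts the security of $\PRF$.
\end{proof}

\section{Further Observations}

Theorem~\ref{thm_lower} applies to circuits of any size, so a stronger pseudorandom function gives a wider gap.

\begin{corollary}
Suppose that Assumption~\ref{as_hard} holds and that, for some $\alpha>0$ and all large $\lambda$, circuits of size $2^{\lambda^\alpha}$ have advantage at most $2^{-\lambda^\alpha}$ against $\PRF$. Then $\mathcal{C}$ is polynomial-time learnable under samplable distributions, while PAC learning it to error $1/4$ requires time $2^{n^{\Omega(1)}}$.
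\end{corollary}

\begin{remark}
We used $g\in\mathsf{E}$ only to place $Q$ in $\mathsf{NTIME}(2^{O(n)})$. For this, it is enough that $g\in\mathsf{NE}\cap\mathsf{coNE}$: guess the truth table of $g$ on $\{0,1\}^m$, with a witness for every entry, and interpolate. So Theorem~\ref{thm_main} also holds under this weaker form of Assumption~\ref{as_hard}.
\end{remark}

One may ask why a circuit lower bound is needed at all. The next proposition shows that every separation gives a verifier with no easy witnesses, in a sense close to that of Impagliazzo, Kabanets, and Wigderson~\cite{ikw}. We say that a circuit \emph{produces} a list of $n$-bit strings if the list consists of the outputs of the circuit on all its inputs.

\begin{proposition}
\label{prop_necessary}
Let $\mathcal{C}'$ be any family with polynomial-size circuits that is polynomial-time learnable under samplable distributions but not polynomial-time PAC learnable. Then there is a randomized algorithm $V$, running in time $\poly(n,s)$, with the following property. For every constant $b$, for infinitely many $n$, and for $s=n^b$, there is a polynomial-size circuit $\varphi$ from $\mathcal{C}'_n$ such that $V(\varphi,s,\cdot)$
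\begin{itemize}
\item accepts some list of $\poly(n,s)$ strings of length $n$ with probability at least $2/3$;
\item rejects every list produced by a circuit of size at most $s$ with probability at least $2/3$.
\end{itemize}
\end{proposition}

\begin{proof}
Run the learner for samplable distributions with parameters $s$ and $\varepsilon=0.01$, and let $N$ be its sample size. Let $L$ be the least power of two that is at least $100(N+1)^2$. The algorithm $V$ rejects all lists whose length is not $L$. On a list of length $L$, it estimates the expected error of the learner for the target $\varphi$ and the uniform distribution on the entries of the list. A constant number of trials gives accuracy $0.01$ with probability $2/3$. It accepts if the estimate exceeds $0.05$. If the list is produced by a circuit of size at most $s$, the expected error is at most $0.01$, which gives the second item.

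Fix $b$. Suppose that, for all large $n$, the learner with $s=n^b$ has expected error at most $0.1$ for all targets and all distributions. Then it has error at most $0.4$ with probability at least $3/4$, and boosting~\cite{schapire} makes $\mathcal{C}'$ polynomial-time PAC learnable, a contradiction. So, for infinitely many $n$, its expected error exceeds $0.1$ for some $\varphi$ and $D$. Form a list of $L$ independent draws from $D$. With probability at least $0.99$, a choice of $N+1$ random positions in the list has no repetitions, and then the chosen entries are independent draws from $D$. Hence, for some list, the expected error exceeds $0.09$. This gives the first item.
\end{proof}

The polynomials here do not depend on $b$. Thus $V$, with advice of length $\poly(n)$, certifies that a list of length $L=n^{O(b)}$ needs circuits of size $L^{\Omega(1)}$. We do not know how to get such a verifier from one-way functions alone.

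\section{Conclusion}

Under two standard assumptions, restricting attention to samplable distributions enlarges the collection of families of polynomial-size circuits that can be learned in polynomial time. Previously, this was known only relative to oracles or under the conjecture of Blanc et al.~\cite{blanc}. The hardness of generating fresh words, which limits the learner in~\cite{jko}, here works in its favor. It is not necessary to stop the distribution from forging, as long as many forgeries cannot be made consistent.

Several questions remain. The existence of explicit evasive sets is still open, and we have not treated the online version of the separation, which is also studied in~\cite{blanc}. Our hard distribution depends on the target through the tags. The distribution-free model allows this, but one could ask for a single distribution that is hard for the whole family. It would also be interesting to replace Assumption~\ref{as_hard} by hardness for deterministic circuits. Our proof uses nondeterminism to find an input on which the sampler outputs a prescribed check, and we see no way to avoid this search.

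\begin{thebibliography}{99}

\bibitem{ak} D. Angluin and M. Kharitonov. When won't membership queries help? \emph{J. Comput. Syst. Sci.}, 50(2), 1995.

\bibitem{bfnw} L. Babai, L. Fortnow, N. Nisan, and A. Wigderson. BPP has subexponential time simulations unless EXPTIME has publishable proofs. \emph{Computational Complexity}, 3, 1993.

\bibitem{bghsv} E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, and S. Vadhan. Short PCPs verifiable in polylogarithmic time. In \emph{CCC}, 2005.

\bibitem{bv} E. Ben-Sasson and E. Viola. Short PCPs with projection queries. In \emph{ICALP}, 2014.

\bibitem{blanc} G. Blanc, C. Koch, J. Lange, C. Strassle, and L.-Y. Tan. Samplability makes learning easier. In \emph{ITCS}, 2026. arXiv:2512.01276.

\bibitem{blum} A. Blum. Separating distribution-free and mistake-bound learning models over the Boolean domain. \emph{SIAM J. Comput.}, 23(5), 1994.

\bibitem{bfkl} A. Blum, M. Furst, M. Kearns, and R. Lipton. Cryptographic primitives based on hard learning problems. In \emph{CRYPTO}, 1993.

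\bibitem{cfn} D. Chaum, A. Fiat, and M. Naor. Untraceable electronic cash. In \emph{CRYPTO}, 1988.

\bibitem{dds} A. De, I. Diakonikolas, and R. Servedio. Learning from satisfying assignments. In \emph{SODA}, 2015.

\bibitem{ff} J. Feigenbaum and L. Fortnow. Random-self-reducibility of complete sets. \emph{SIAM J. Comput.}, 22(5), 1993.

\bibitem{ggm} O. Goldreich, S. Goldwasser, and S. Micali. How to construct random functions. \emph{J. ACM}, 33(4), 1986.

\bibitem{guv} V. Guruswami, C. Umans, and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 56(4), 2009.

\bibitem{hill} J. H{\aa}stad, R. Impagliazzo, L. Levin, and M. Luby. A pseudorandom generator from any one-way function. \emph{SIAM J. Comput.}, 28(4), 1999.

\bibitem{hn} S. Hirahara and M. Nanashima. On worst-case learning in relativized Heuristica. In \emph{FOCS}, 2021.

\bibitem{ikw} R. Impagliazzo, V. Kabanets, and A. Wigderson. In search of an easy witness: exponential time vs.\ probabilistic polynomial time. \emph{J. Comput. Syst. Sci.}, 65(4), 2002.

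\bibitem{jko} H. Jimenez, A. Kozachinskiy, and V. Opazo. Polynomial-time mistake-bounded language generation. arXiv:2606.16077, 2026.

\bibitem{klz} A. Kalavasis, S. Li, and M. Zampetakis. PAC learning to sample: on computational aspects of language generation. arXiv:2611.33464, 2026.

\bibitem{kpr} J. Kleinberg, C. Peale, and O. Reingold. Mistake-bounded language generation. arXiv:2605.10809, 2026.

\bibitem{lamport} L. Lamport. Constructing digital signatures from a one way function. Technical Report CSL-98, SRI International, 1979.

\bibitem{mv} P. B. Miltersen and N. V. Vinodchandran. Derandomizing Arthur--Merlin games using hitting sets. \emph{Computational Complexity}, 14(3), 2005.

\bibitem{rv} A. Risteski and T.-D. Vuong. A computational phase transition for learning-to-sample from Ising models. arXiv:2605.24752, 2026.

\bibitem{schapire} R. Schapire. The strength of weak learnability. \emph{Machine Learning}, 5(2), 1990.

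\bibitem{tv} L. Trevisan and S. Vadhan. Extracting randomness from samplable distributions. In \emph{FOCS}, 2000.

\bibitem{uv} J. Ullman and S. Vadhan. PCPs and the hardness of generating private synthetic data. In \emph{TCC}, 2011.

\bibitem{valiant} L. Valiant. A theory of the learnable. \emph{Commun. ACM}, 27(11), 1984.

\bibitem{xiao} D. Xiao. Learning to create is as hard as learning to appreciate. In \emph{COLT}, 2010.

\end{thebibliography}

\end{document}
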